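\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\C}{\mathcal C}
\newcommand{\V}{\mathcal V}
\newcommand{\gen}[1]{\langle #1\rangle}

\title[Strong contraction in mapping class groups]{Strong contraction in Cayley graphs of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mapping class group of a surface of finite type has a finite generating set for which every pseudo-Anosov element is strongly contracting in the Cayley graph. In genus at least two it also has a finite generating set for which no element is strongly contracting. Along the way we give a method for converting a geometric action on a graph into a word metric without losing strong contraction.
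\end{abstract}

\maketitle

\section{Introduction}

Much of the geometry of mapping class groups rests on the principle that pseudo-Anosov elements behave like loxodromic isometries of a hyperbolic space. A particularly useful form of this behaviour is strong contraction. A subset $Y$ of a geodesic space is \textbf{strongly contracting} if the balls disjoint from $Y$ have uniformly bounded closest point projections to $Y$. An isometry $\varphi$ is strongly contracting if the orbits of $\gen\varphi$ are strongly contracting quasi-geodesics.

This property is the starting point of many counting theorems \cite{ACT,Yang}. For a proper action it also implies that $\varphi$ is \textbf{generalized loxodromic}, that is, loxodromic for some acylindrical action on a hyperbolic space \cite{BBF,Osin}. However, it is not preserved by quasi-isometries, or even by a change of finite generating set \cite{ACGH}. For mapping class groups the following is known.
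\begin{itemize}
\item Pseudo-Anosov elements are strongly contracting in Teichm\"uller space \cite{Minsky}, and in an injective metric space on which the group acts properly and coboundedly \cite{HHP,SZ}. In every Cayley graph they have the weaker Morse property \cite{Behrstock}.
\item In a braid group modulo its centre, they are strongly contracting for the Garside generators \cite{CW}.
\item For the five-punctured sphere, Rafi and Verberne found a generating set for which a certain pseudo-Anosov element is not strongly contracting. They also showed that word geodesics need not project to uniform unparametrized quasi-geodesics in the curve graph \cite{RV}.
\end{itemize}
Two questions have remained open; see Ding and Yang \cite{DY} for a recent statement. Does a mapping class group have a strongly contracting element for \emph{some} finite generating set? Does it have one for \emph{every} finite generating set? We answer both.

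\subsection{Mapping class groups}
Throughout, $\Sigma$ is a connected oriented surface of genus $g$ with $p$ punctures and no boundary, and $3g-3+p\geq2$. (In the remaining cases $\Mod(\Sigma)$ is finite or virtually free.) We fix a vertex $o$ of the curve graph $\C(\Sigma)$. Generating sets are always symmetric.

\begin{theorem}\label{thm:main}
There is a finite generating set $S$ of $\Mod(\Sigma)$ with the following properties.
\begin{enumerate}
\item Every pseudo-Anosov element, and every convex cocompact subgroup, is strongly contracting in $\Cay(\Mod(\Sigma),S)$.
\item There is a constant $R$ such that, if $u$ lies on a geodesic of this Cayley graph from $x$ to $y$, then $uo$ is within $R$ of every geodesic of $\C(\Sigma)$ from $xo$ to $yo$.
\end{enumerate}
\end{theorem}

Part (2) says that word geodesics project to uniform unparametrized quasi-geodesics. Thus both phenomena of \cite{RV} can be avoided. At the other extreme, the failure of contraction can affect all elements at once.

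\begin{theorem}\label{thm:none}
If $\Sigma$ has genus at least two, then there is a finite generating set $S'$ of $\Mod(\Sigma)$ such that no element is strongly contracting in $\Cay(\Mod(\Sigma),S')$.
\end{theorem}

\subsection{Adding shortcuts}
Our approach comes from Abbott and Hume \cite[\S3]{AH}. Faced with an axis in a small cancellation group which is not strongly contracting, they change the space until it is. They attach shortcuts of carefully chosen lengths and label them by new letters, so that different shortcuts do not interfere. The outcome is a Cayley graph of an overgroup, with respect to an infinite generating set. To prove Theorem \ref{thm:main} we must carry out such a construction with finitely many generators and without enlarging the group. We do so in two stages.

First we attach shortcuts through the mapping class groups of subsurfaces. Travel inside a subsurface is cheap, but entering it incurs a toll which grows rapidly with the complexity of the ambient surface.

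\begin{theorem}\label{thm:graph}
The group $\Mod(\Sigma)$ acts geometrically on a locally finite graph in which the orbits of all convex cocompact subgroups are strongly contracting.
\end{theorem}

This graph has many orbits of vertices. In the second stage we join them by further shortcuts. The role of the new letters of \cite{AH} is now played by long elements of the group whose translates have little overlap. This stage is quite general.

\begin{theorem}\label{thm:transfer}
Let $G$ be an acylindrically hyperbolic group acting geometrically on a locally finite graph $X$ with base vertex $v$. Suppose that every generalized loxodromic element of $G$ is strongly contracting in $X$. Then there are a finite generating set $S$ of $G$ and a constant $\Delta$ such that:
\begin{enumerate}
\item if $u$ lies on a geodesic of $\Cay(G,S)$ from $x$ to $y$, then
\[ d_X(xv,uv)+d_X(uv,yv)\leq d_X(xv,yv)+\Delta; \]
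\item if $Y\subseteq G$ and $Yv$ is strongly contracting in $X$, then $Y$ is strongly contracting in $\Cay(G,S)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:cubes}
A group which acts properly and cocompactly on a CAT(0) cube complex has a finite generating set for which every Morse element is strongly contracting.
\end{corollary}

\subsection{Questions}
\begin{enumerate}
\item Does $\operatorname{Out}(F_n)$, for $n\geq3$, have a strongly contracting element in some locally finite Cayley graph?
\item Does Corollary \ref{cor:cubes} hold for all CAT(0) groups? Our proof needs finitely many orbits of vertices.
\item Are pseudo-Anosov elements strongly contracting for the Humphries generators?
\end{enumerate}

\subsection*{Plan of the paper}
Background is collected in \S\ref{sec:prelim}. The positive results are in \S\ref{sec:positive}, where we prove Theorem \ref{thm:transfer} and Corollary \ref{cor:cubes}, then Theorem \ref{thm:graph}, and deduce Theorem \ref{thm:main}. Theorem \ref{thm:none} is proved in \S\ref{sec:negative}.

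\section{Preliminaries}\label{sec:prelim}

Graphs are connected, and we identify a graph with its vertex set equipped with the path metric. An action on a locally finite graph is \textbf{geometric} if vertex stabilizers are finite and there are finitely many orbits of vertices.

\subsection{Strong contraction}
Let $Y$ be a non-empty subset of a graph $X$. Write $\pi_Y(x)$ for the set of points of $Y$ closest to $x$, and put $d_Y(A,A')=\diam(\pi_Y(A)\cup\pi_Y(A'))$. Thus $Y$ is strongly contracting if $d_Y(x,z)$ is bounded over all pairs with $d(x,z)\leq d(x,Y)$.

We use the following standard facts; see \cite{ACT,BBF,Yang}. If $Y$ is strongly contracting, there is a constant $B$ such that:
\begin{itemize}
\item[(C1)] $d_Y(x,y)\leq d(x,y)+B$ for all $x,y$;
\item[(C2)] if $d_Y(x,y)\geq B$, then every geodesic from $x$ to $y$ passes within $B$ of each point of $\pi_Y(x)\cup\pi_Y(y)$.
\end{itemize}
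Suppose that $G$ acts geometrically on $X$ and that $\varphi\in G$ is strongly contracting. Then $\varphi$ lies in a unique maximal virtually cyclic subgroup $E(\varphi)$. We call the sets $gE(\varphi)v$, indexed by the cosets of $E(\varphi)$, \textbf{axes}. They are strongly contracting, and $B$ may be chosen so that for distinct axes $Y,Z$ we also have:
\begin{itemize}
\item[(C3)] $\diam\pi_Y(Z)\leq B$;
\item[(C4)] $\min\{d_Y(x,Z),d_Z(x,Y)\}\leq B$ for all $x$.
\end{itemize}

We will recognize strongly contracting sets by the following criterion.

\begin{lemma}\label{lem:criterion}
A subset $Y$ of a graph $X$ is strongly contracting if and only if there are a constant $C$ and a coarsely Lipschitz map $\pi\colon X\to Y$, moving each point of $Y$ by at most $C$, such that
\begin{equation}\label{eq:criterion}
d(\pi x,\pi y)\geq C\quad\Longrightarrow\quad d(x,\pi x)+d(\pi x,y)\leq d(x,y)+C.
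\end{equation}
\end{lemma}

\begin{proof}
If $Y$ is strongly contracting, choose $\pi x\in\pi_Y(x)$ and apply (C1) and (C2).

Conversely, suppose $d(x,z)\leq d(x,Y)$. Since $d(x,Y)\leq d(x,\pi x)$, condition \eqref{eq:criterion} gives $d(\pi x,\pi z)<C$ or $d(\pi x,z)\leq C$. In both cases $d(\pi x,\pi z)$ is uniformly bounded. Taking $z\in\pi_Y(x)$ shows that $\pi_Y(x)$ is uniformly close to $\pi x$, for every $x$. Hence $d_Y(x,z)$ is uniformly bounded whenever $d(x,z)\leq d(x,Y)$.
\end{proof}

The existence of such a map is unaffected by bounded additive changes to the metric. It may also be checked on a coarsely dense subset containing $Y$.

\subsection{Subsurfaces}
Our induction involves connected oriented surfaces $W$ of finite type which have boundary as well as punctures. If there are $b$ boundary components, the \textbf{complexity} is $\xi(W)=3g-3+p+b$, except that annuli are given complexity $0$. The group $\Mod(W)$ fixes $\partial W$ pointwise and may permute the punctures.

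Suppose $\xi(W)\geq1$, and parametrize each boundary component compatibly with the orientation. Let $M(W)$ be the group of orientation-preserving mapping classes which may permute the boundary components, respecting these parametrizations. It is finitely generated and contains $\Mod(W)$ as a normal subgroup of finite index. It acts on the curve graph $\C(W)$ with finitely many orbits of vertices and edges, and twists about components of $\partial W$ act trivially. The graph $\C(W)$ is hyperbolic \cite{MM1}. When $\xi(W)=1$ it is the Farey graph.

A \textbf{domain} of $W$ is an isotopy class of connected subsurfaces $V$, such that $V$ is an annulus or $\xi(V)\geq1$, and no boundary component of $V$ bounds a disc with at most one puncture. Proper domains have smaller complexity than $W$. Inclusion induces a homomorphism $\Mod(V)\to\Mod(W)$, not always injective, which we suppress from the notation.

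A proper domain is \textbf{inner} unless it is an annulus parallel to $\partial W$. For an inner domain $V$, we write $\partial V$ for the non-empty multicurve formed by those boundary components which are vertices of $\C(W)$. A curve \textbf{cuts} $V$ if it cannot be isotoped off $V$.

Two inner domains are \textbf{nested} if one can be isotoped into the other. This includes a domain and an annulus about one of its boundary curves. They are \textbf{disjoint} if they are not nested and have disjoint representatives. Otherwise they \textbf{overlap}, and then the boundary of each cuts the other.

Fix a curve $o$ in $W$ and a finite filling set of curves $\mu$ containing $o$. If $U$ is $W$ or an inner domain, $d_U(A,A')$ denotes the diameter of the subsurface projection of $A\cup A'$ to $\C(U)$. There is a constant $M$ for which the following hold. Items (S1), (S2) and (S4) are from \cite{MM2}, and (S3) is from \cite{Behrstock}.
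\begin{itemize}
\item[(S1)] For each finite set of curves $A$ we have $\sup_U d_U(A,A)<\infty$. If $A$ is a multicurve, this supremum is at most $M$.
\item[(S2)] If every vertex of a geodesic of $\C(W)$ cuts the inner domain $U$, then its projection to $\C(U)$ has diameter at most $M$.
\item[(S3)] If $U$ and $V$ overlap, then $\min\{d_U(g\mu,\partial V),d_V(g\mu,\partial U)\}\leq M$ for all $g\in M(W)$.
\item[(S4)] If $W=\Sigma$, then for each $E$ only finitely many $g\in\Mod(\Sigma)$ satisfy $d_U(\mu,g\mu)\leq E$ for every domain $U$.
\end{itemize}

\begin{lemma}\label{lem:support}
Let $V$ be an inner domain. Then $d_U(\mu,h\mu)$ is bounded over all $h\in\Mod(V)$ and all $U$ which are equal to $W$ or are inner domains that cannot be isotoped into $V$.
\end{lemma}

\begin{proof}
Let $A$ consist of $\partial V$ together with a finite filling set of curves in each complementary component of $V$ of positive complexity. Some $\beta\in A$ cuts $U$, and $h\beta=\beta$. Hence
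\[
d_U(\mu,h\mu)\leq d_U(\mu,\beta)+d_{h^{-1}U}(\beta,\mu),
\]
which is bounded by (S1).
\end{proof}

A finitely generated subgroup $H\leq\Mod(\Sigma)$ is \textbf{convex cocompact} if its orbit map to $\C(\Sigma)$ is a quasi-isometric embedding; see \cite{KL}. In that case $Ho$ is quasi-convex, and $d_U(h\mu,h'\mu)$ is bounded over all $h,h'\in H$ and all proper domains $U$ \cite{KL,DT}. A pseudo-Anosov element generates a convex cocompact subgroup \cite{MM1}.

\section{Generating sets with strongly contracting elements}\label{sec:positive}

\subsection{From graphs to Cayley graphs}
If a finite set $\Omega\subseteq X$ meets every orbit, then the adjacencies between its translates define a Cayley graph. A path in this graph travels in $X$, but may jump between points of a translate of $\Omega$ at no cost. We place the points of $\Omega$ at the tips of a large star, chosen so that the jumps made by a geodesic can never cancel.

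\begin{proof}[Proof of Theorem \ref{thm:transfer}]
We begin with (1), and write $d=d_X$.

By \cite[Theorem 2.24]{DGO}, $G$ has a maximal finite normal subgroup $F$ and a hyperbolically embedded subgroup $\gen\varphi\times F$ with $\varphi$ of infinite order. This subgroup is almost malnormal, so it equals $E(\varphi)$. Also, $\varphi$ is generalized loxodromic by \cite[Theorem 1.4]{Osin}, and so it is strongly contracting.

Since $F$ is normal, its orbits in $X$ have uniformly bounded diameter. The map $X\to X/F$ therefore changes distances by a bounded amount, and $\varphi$ remains strongly contracting by Lemma \ref{lem:criterion}. If $\bar S$ satisfies (1) for the action of $G/F$ on $X/F$, then the preimage of $\bar S\cup\{1\}$ satisfies (1) for $G$. We may thus assume that $E(\varphi)=\gen\varphi$. By (C3), no non-trivial element now stabilizes two distinct axes.

\smallskip\noindent\emph{The generating set.}
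Let $v_1,\dots,v_N$ represent the orbits of vertices. Choose $b\notin\gen\varphi$, and choose $b_1,\dots,b_N$ in distinct left cosets of $\gen\varphi$. Let $L$ be large. Constants implicit in $O(\cdot)$ will depend neither on $L$ nor on the geodesic under consideration.

The sequence $d(v,\varphi^kv)$ is unbounded and has bounded increments. So there is $\eta>0$, independent of $L$, for which we can choose exponents $k_{j,t}$, with $1\leq j\leq N$ and $1\leq t\leq8$, such that the numbers
\[ L_{j,t}=d(v,\varphi^{k_{j,t}}v) \]
lie in $[L,1.01L]$ and differ pairwise by at least $\eta L$. Put
\[
r_j=b_j\varphi^{k_{j,1}}b\,\varphi^{k_{j,2}}b\cdots b\,\varphi^{k_{j,8}},
\qquad \Omega=\{r_1v_1,\dots,r_Nv_N\},
\]
and let $S=\{g\neq1\mid d(\Omega,g\Omega)\leq1\}$. This set is finite. The translates of $\Omega$ cover $X$, so $S$ generates $G$, and
\begin{equation}\label{eq:compare}
d_S(g,g')\leq\max\{1,d(u,u')\}\qquad\text{for } u\in g\Omega,\ u'\in g'\Omega.
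\end{equation}

\smallskip\noindent\emph{Chains.}
Let $r_{j,t}$ be the prefix of $r_j$ which precedes $\varphi^{k_{j,t}}$, and put $A_{j,t}=r_{j,t}\gen\varphi v$. Take distinct points $x=gr_iv_i$ and $y=gr_jv_j$ of $g\Omega$. The \textbf{chain} from $x$ to $y$ is the sequence of axes
\[
(Y_1,\dots,Y_{16})=(gA_{i,8},\dots,gA_{i,1},gA_{j,1},\dots,gA_{j,8}).
\]
The corresponding power of $\varphi$ determines an entry point $p_s$ and an exit point $q_s$ on $Y_s$. The number $L_s=d(p_s,q_s)$ is the $L_{j,t}$ with the same indices as the axis. The distances $d(x,p_1)$, $d(q_s,p_{s+1})$ and $d(q_{16},y)$ are $O(1)$. We call $x,p_1,q_1,\dots,q_{16},y$ the \textbf{marked points}.

By (C1) and (C3), the projection to an axis $Z$ changes by $O(1)$ between consecutive marked points, except between $p_s$ and $q_s$ when $Y_s=Z$. Consecutive axes in a chain are distinct by construction. In fact all sixteen are distinct. Otherwise take $Y_s=Y_{s'}$ with $s'-s>0$ minimal. Then $Y_{s+1}$ occurs only once among $Y_s,\dots,Y_{s'}$, so $d_{Y_{s+1}}(q_s,p_{s'})\geq L-O(1)$, contrary to (C3). We conclude:
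\begin{itemize}
\item[($*$)] The marked points project to a set of diameter $O(1)$ in any axis outside the chain. In $Y_s$, those up to $p_s$ project within $O(1)$ of $p_s$, and the others project within $O(1)$ of $q_s$.
\end{itemize}
Repeated use of (C2) now gives
\begin{equation}\label{eq:long}
d(x,p_s)\geq(s-1)L-O(1),\qquad d(q_s,y)\geq(16-s)L-O(1).
\end{equation}

\smallskip\noindent\emph{A jump is not cancelled by travel in $X$.}
Let $g_0,\dots,g_n$ be a geodesic of $\Cay(G,S)$, with $n\geq1$. Choose $y_i\in g_i\Omega$ and $x_{i+1}\in g_{i+1}\Omega$ at distance at most one. An index $0<i<n$ is a \textbf{jump} if $x_i\neq y_i$. If $i<i'$ are consecutive in the set consisting of $0$, $n$ and the jumps, then $y_i,x_{i+1},\dots,x_{i'}$ is a possibly degenerate geodesic of $X$, by \eqref{eq:compare}.

Consider a jump from $x$ to $y$, with chain as above. Let $[w,x]$ and $[y,w']$ be the geodesics of $X$ which precede and follow it. Define
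\[
a=\max\{s\mid d_{Y_s}(w,p_s)>\sqrt L\},\qquad
c=\min\{s\mid d_{Y_s}(w',q_s)>\sqrt L\}.
\]
If the first set is empty, put $a=0$ and $p_0=x$. If the second is empty, put $c=17$ and $q_{17}=y$.

By ($*$) and (C2), there are vertices $u\in[w,x]$ and $u'\in[y,w']$ within $O(1)$ of $p_a$ and $q_c$ respectively. The word geodesic takes at least $d(u,x)+d(y,u')$ steps between them. So \eqref{eq:compare} and \eqref{eq:long} give
\[
\big(15-(c-a)\big)L-O(1)\leq d(u,u')+1\leq1.01L\big(|c-a|+1\big)+O(1).
\]
For large $L$ this fails whenever $-15\leq c-a\leq5$. Hence $c-a\geq6$, and
\begin{equation}\label{eq:survive}
d_{Y_s}(w,p_s)\leq\sqrt L,\quad d_{Y_s}(w',q_s)\leq\sqrt L\qquad(a+1\leq s\leq a+5).
\end{equation}
We call $Z=Y_{a+3}$ the \textbf{pivot} of the jump.

\smallskip\noindent\emph{A jump is not cancelled by the next jump.}
Suppose that our jump takes place in $g\Omega$ and that the next one takes place in $g'\Omega$. Then $g\neq g'$, and $w'$ is the first marked point of the next chain. We claim that every marked point $z$ of the next chain satisfies
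\begin{equation}\label{eq:next}
d_Z(z,q_{a+3})\leq\sqrt L.
\end{equation}
Suppose not, and let $s\in\{a+4,a+5\}$. The axis $Y_s$ projects to $Z$ within $O(1)$ of $q_{a+3}$, so $d_Z(z,Y_s)>B$. By (C4) and ($*$), $z$ projects to $Y_s$ within $O(1)$ of $p_s$. With \eqref{eq:survive} this gives
\[ d_{Y_s}(w',z)=L_s+O(\sqrt L). \]
Now apply ($*$) to the next chain. It shows that $Y_s$ belongs to that chain too, with entry and exit points at distance $L_s+O(\sqrt L)$. Since the $L_{j,t}$ are $\eta L$-separated, $Y_s=gA_{j,t}=g'A_{j,t}$ for a single pair $(j,t)$. Thus $g'g^{-1}$ stabilizes both $Y_{a+4}$ and $Y_{a+5}$, which is impossible.

This proves \eqref{eq:next}. Symmetrically, the marked points of the previous chain project to $Z$ within $\sqrt L$ of $p_{a+3}$.

\smallskip\noindent\emph{Conclusion of \textup{(1)}.}
Let $Z_1,\dots,Z_m$ be the successive pivots, with entry points $P_k$ and exit points $Q_k$. By \eqref{eq:next}, both $P_{k+1}$ and $Q_{k+1}$ project to $Z_k$ within $\sqrt L$ of $Q_k$. In particular $Z_k\neq Z_{k+1}$.

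We show that $d_{Z_k}(y_0,P_k)\leq\sqrt L+B$ for every $k$. For $k=1$ this follows from \eqref{eq:survive}. If it holds for $k$, then $d_{Z_k}(y_0,Z_{k+1})>B$, so $d_{Z_{k+1}}(y_0,Z_k)\leq B$ by (C4). As $Q_k$ projects to $Z_{k+1}$ within $\sqrt L$ of $P_{k+1}$, it holds for $k+1$. In the same way $d_{Z_k}(x_n,Q_k)\leq\sqrt L+B$.

Fix $L$ large enough for all of the above. By (C2), a geodesic from $y_0$ to $x_n$ passes uniformly close to each $P_k$. Hence the inequality in (1) holds, with some uniform constant, whenever $u$ is the vertex at a jump.

For an arbitrary $u=g_l$, take $i\leq l\leq i'$ consecutive among $0$, $n$ and the jumps. Apply the case just proved to $g_i$ on $g_0,\dots,g_n$, and then to $g_{i'}$ on $g_i,\dots,g_n$. Up to a uniform additive error, this gives
\[
d(y_0,x_n)\geq d(y_0,y_i)+d(y_i,x_{i'})+d(x_{i'},x_n).
\]
Since $g_l\Omega$ meets a geodesic from $y_i$ to $x_{i'}$, part (1) follows.

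\smallskip\noindent\emph{Proof of \textup{(2)}.}
We return to the original group and graph, and abbreviate $d(xv,yv)$ to $d(x,y)$. This pseudo-metric is quasi-isometric to $d_S$. Choose $\pi x\in Y$ with $(\pi x)v\in\pi_{Yv}(xv)$, and let $B$ be as in (C1) and (C2) for $Yv$. There is $J$ such that $d(\pi x,\pi x')\leq J$ whenever $d_S(x,x')\leq1$.

Suppose $d(\pi x,\pi y)\geq2B+J$. On a word geodesic from $x$ to $y$, let $u$ be the first vertex with $d(\pi x,\pi u)\geq B$. Then $d(\pi x,\pi u)\leq B+J$ and $d(\pi u,\pi y)\geq B$. By (C2),
\[
d(x,u)+d(u,y)\geq d(x,\pi u)+d(\pi u,y)+2d(u,\pi u)-4B.
\]
Part (1) now gives $2d(u,\pi u)\leq\Delta+4B$. So the word geodesic passes uniformly close to $\pi x$, and Lemma \ref{lem:criterion} applies in $\Cay(G,S)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cubes}]
Morse elements are strongly contracting in the $1$-skeleton \cite{Genevois}. We may assume that the group has a Morse element and is not virtually cyclic, so it is acylindrically hyperbolic \cite{BBF,Osin}. Generalized loxodromic elements are Morse \cite{Sisto}, so Theorem \ref{thm:transfer} applies.
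\end{proof}

\subsection{Shortcuts through subsurfaces}
We now work towards Theorem \ref{thm:graph}. For one surface $W$ of each homeomorphism type we define a symmetric, subadditive, integer-valued length function $|\cdot|_W$, by induction on complexity. For an annulus with twist $T$, set $|T^k|=|k|$. For $\xi(W)\geq1$ the function will be defined on all of $M(W)$.

If $V$ is a proper domain of $W$, an identification of $V$ with its model gives a function $|\cdot|_V$ on $\Mod(V)$. For an annulus it is independent of the identification. Otherwise, two identifications differ by conjugation in $M(V)$, which changes lengths by a bounded amount. This is the reason for using $M(V)$. We fix one identification for each domain.

Fix a finite generating set $S_W$ of $M(W)$, and a finite set of \textbf{standard} curves representing the $M(W)$-orbits of curves. Fix also a finite set $\V$ of proper domains which meets every $M(W)$-orbit of proper domains and contains:
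\begin{itemize}
\item the annuli about the standard curves and about the components of $\partial W$;
\item the complementary components of positive complexity of each standard curve.
\end{itemize}

\begin{definition}
A \textbf{letter} is either an element of $S_W$, with \textbf{weight} $0$, or an element $h\in\Mod(V)$ for a specified $V\in\V$, with weight $|h|_V$. A \textbf{word} $w$ is a finite sequence of letters. We write $\#w$ for the number of its letters and $\wt(w)$ for the sum of their weights. Given a positive integer $\lambda_W$, the \textbf{toll}, the \textbf{cost} of $w$ is
\[ \lambda_W\cdot\#w+\wt(w). \]
We let $|g|_W$ be the least cost of a word representing $g\in M(W)$, and call a word attaining it \textbf{optimal}. The \textbf{shadow} of a word is the sequence of images of $o$ under its prefixes.
\end{definition}

By Lemma \ref{lem:support} there is $J$ such that every letter moves $o$ by at most $J$. We write $D(g)=d_W(o,go)$. The toll will be chosen to achieve the following.

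\begin{proposition}\label{prop:toll}
If $\lambda_W$ is sufficiently large, then:
\begin{enumerate}
\item the shadows of optimal words, parametrized by the number of letters, are uniform quasi-geodesics in $\C(W)$;
\item for each $\Delta$ there is $R$ such that, if $|u|_W+|u^{-1}g|_W\leq|g|_W+\Delta$, then $uo$ is within $R$ of every geodesic from $o$ to $go$.
\end{enumerate}
\end{proposition}

We assume from now on that tolls have been chosen, and that this proposition holds, in all complexities less than $\xi(W)$. We will use two estimates, in which the errors do not depend on $h$.
\begin{itemize}
\item[(L1)] Conjugation by a fixed $f\in M(W)$ takes $h\in\Mod(V)$ to an element of $\Mod(fV)$ of length $|h|_V+O(1)$.
\item[(L2)] If $V$ can be isotoped into $V'$, and $|\cdot|_{V'}$ has been defined, then $|h|_{V'}\leq|h|_V+O(1)$ for $h\in\Mod(V)$.
\end{itemize}
Estimate (L1), and (L2) for $V=V'$, follow from the remark on identifications. In the remaining case of (L2), a fixed element of $M(V')$ conjugates each $h$ to a single letter.

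\begin{lemma}\label{lem:realize}
For any choice of tolls, $M(W)$ acts freely and geometrically on a locally finite graph $X_W$ with a vertex $v_W$ such that $d(v_W,gv_W)=2|g|_W$ for all $g$.
\end{lemma}

\begin{proof}
To an annulus we assign a line on which the twist translates by $2$. For $W$, begin with the vertex set $M(W)$, and join $g$ to $gs$ by a path of length $2\lambda_W$ for each $s\in S_W$. For each $V\in\V$, add the induced graph $M(W)\times_{\Mod(V)}X_V$, and join each $g\in M(W)$ to $[g,v_V]$ by a path of length $\lambda_W$.

By induction $\Mod(V)$ acts freely on $X_V$ with finite quotient. So $M(W)$ acts freely on the new graph with finite quotient. Each component of the induced graph is a copy of the quotient of $X_V$ by the kernel of $\Mod(V)\to\Mod(W)$. Hence the shortest excursion through it from $g$ to $g'$ has length $2\lambda_W+2\min|h|_V$, the minimum being over those $h\in\Mod(V)$ which represent $g^{-1}g'$. The formula follows, with $v_W=1$.
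\end{proof}

\subsection{Rewriting words with boundedly many letters}
Strong contraction survives additive errors but not multiplicative ones. We therefore need to simplify words while increasing their weight by only a bounded amount. It is convenient to argue with sequences $(g_n)$ in $M(W)$. In this context ``fixed'' means independent of $n$, and $O(1)$ means bounded in $n$. We pass freely to subsequences and usually omit the index $n$.

\begin{definition}
An \textbf{expansion} of a sequence $g=(g_n)$ is a factorization
\[ g=z\,h_1\cdots h_k\,f \]
of the following form. The integer $k$ and the element $f\in M(W)$ are fixed. Each $h_i$ lies in $\Mod(V_i)$ for a fixed inner domain $V_i$. The element $z=\prod_\beta T_\beta^{t_\beta}$ is a product of twists about the components of $\partial W$. The \textbf{weight} of the expansion is $\sum|t_\beta|+\sum|h_i|_{V_i}$.

A \textbf{swap} interchanges adjacent terms with disjoint domains. The expansion is \textbf{reduced} if:
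\begin{itemize}
\item[(R1)] $d_{V_i}(\mu,h_i\mu)\to\infty$ for each $i$;
\item[(R2)] no sequence of swaps, including the empty one, produces adjacent terms with nested domains.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:reduce}
Let $g_n$ be represented by words $w_n$ with $\#w_n$ bounded. Then a subsequence has a reduced expansion of weight at most $\wt(w_n)+O(1)$.
\end{lemma}

\begin{proof}
On a subsequence, the letters from $S_W$, their positions, and the domains of the other letters are all fixed. Move the letters from $S_W$ to the right, conjugating the terms they pass. Then collect the twists about $\partial W$, which are central in $\Mod(W)$, on the left. By (L1) this gives an expansion of weight at most $\wt(w_n)+O(1)$.

To an expansion associate the list recording how many of the $V_i$ have each complexity, starting from the largest. Among all expansions of subsequences with weight at most $\wt(w_n)+O(1)$, take one whose list is lexicographically least.

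If (R2) fails, perform the swaps and multiply the two terms together in the larger domain. By (L2) the weight grows by at most $O(1)$. The list decreases, which is a contradiction.

If (R1) fails, we may assume that $d_{V_i}(\mu,h_i\mu)$ is bounded for some $i$. If $V_i$ is an annulus, then $h_i$ is fixed on a subsequence. Otherwise, Proposition \ref{prop:toll}(1) for $V_i$ shows that optimal words for $h_i$ in $M(V_i)$ have boundedly many letters. Arguing as in the first paragraph, we find on a subsequence that
\[ h_i=h'_1\cdots h'_r\,f'. \]
Here the $h'_l$ are supported in fixed proper domains of $V_i$ and have total length at most $|h_i|_{V_i}+O(1)$. The element $f'$ is fixed, and it lies in $\Mod(V_i)$ because all the other factors do.

In either case, substitute into the expansion, move the fixed factor to the right, and move any twists about $\partial W$ to the left. The weight grows by at most $O(1)$. One term has been replaced by terms of smaller complexity, or by none, so the list again decreases.
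\end{proof}

Given a reduced expansion, put
\[ p_i=h_1\cdots h_i,\qquad U_i=p_{i-1}V_i=p_iV_i. \]
The next lemma says that no term is cancelled. Its proof is the ping-pong argument of Clay, Leininger and Mangahas \cite{CLM}.

\begin{lemma}\label{lem:pingpong}
In a reduced expansion, for each $i$,
\[
d_{U_i}(\mu,p_{i-1}\mu)=O(1),\quad d_{U_i}(p_{i-1}\mu,p_i\mu)\to\infty,\quad d_{U_i}(p_i\mu,g\mu)=O(1).
\]
Consequently $d_{U_i}(\mu,g\mu)\to\infty$. If $V_i$ and $V_{i+1}$ overlap, then also
\begin{equation}\label{eq:order}
d_{U_i}(\mu,\partial U_{i+1})\to\infty\quad\text{and}\quad d_{U_{i+1}}(\partial U_i,g\mu)\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
The middle estimate is (R1). We prove the first by induction on $i$. Let $l<i$ be the largest index such that $V_l$ and $V_i$ are not disjoint, with $l=0$ if there is none. Put $q=h_{l+1}\cdots h_{i-1}$. Each factor of $q$ preserves $V_i$, so Lemma \ref{lem:support} gives $d_{V_i}(\mu,q\mu)=O(1)$. Therefore
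\[
d_{U_i}(\mu,p_{i-1}\mu)=d_{V_i}(p_l^{-1}\mu,q\mu)=d_{V_i}(p_l^{-1}\mu,\mu)+O(1).
\]
If $l=0$ we are done. Otherwise $V_l$ and $V_i$ overlap, by (R2). The inductive hypothesis and (R1) give $d_{V_l}(p_l^{-1}\mu,\mu)\to\infty$, and hence $d_{V_l}(p_l^{-1}\mu,\partial V_i)\to\infty$. By (S3), $d_{V_i}(p_l^{-1}\mu,\partial V_l)\leq M$ for large $n$. Since $\partial V_l$ is fixed, the first estimate follows.

The same argument for $h_k^{-1}\cdots h_1^{-1}$ bounds $d_{U_i}(p_i\mu,p_k\mu)$. As $g\mu=p_kf\mu$, the third estimate follows from (S1). Finally, \eqref{eq:order} follows from (S1), since $\partial U_i=p_i\partial V_i$ and $\partial U_{i+1}=p_i\partial V_{i+1}$.
\end{proof}

We can now compress words. The essential point is that $K$ below does not depend on $m$, and that no constant depends on $\lambda_W$.

\begin{proposition}\label{prop:compress}
There is a constant $K$, and for each $m$ a constant $C_m$, with the following property. If $g\in M(W)$ is represented by a word $w$ with $\#w\leq m$, then it is represented by a word $w'$ with
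\[ \#w'\leq K(D(g)+1)\quad\text{and}\quad\wt(w')\leq\wt(w)+C_m. \]
\end{proposition}

\begin{proof}
We first ignore weights. Let $\beta$ be a standard curve. Consider the twist $T_\beta$, the twists about $\partial W$, and the mapping class groups of the complementary components of $\beta$ of positive complexity. These commute with one another and generate a finite index subgroup of the stabilizer of $\beta$. So every element of that stabilizer is a product of boundedly many letters. Since $\C(W)$ is connected and has finitely many orbits of edges, there is $K_1$ such that every $e\in M(W)$ is a product of at most $K_1(D(e)+1)$ letters.

Now take any sequence of words $w_n$ with at most $m$ letters, representing elements $g_n$. It suffices to find, along a subsequence, words $w_n'$ for $g_n$ with at most $K(D(g_n)+1)$ letters and weight at most $\wt(w_n)+O(1)$, where $K$ depends neither on $m$ nor on the sequence.

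We may assume that $D=D(g)$ is fixed, since $D\leq Jm$. Take a reduced expansion as in Lemma \ref{lem:reduce}, and a geodesic $o=\gamma_0,\dots,\gamma_D=go$ in $\C(W)$. By Lemma \ref{lem:pingpong}, (S1) and (S2), for large $n$ some $\gamma_j$ does not cut $U_i$. Let $j(i)$ be the least such $j$. We may assume that it is fixed.

\smallskip\noindent\emph{Sorting the terms.}
Suppose that $j(i+1)<j(i)$ and that $V_i$ and $V_{i+1}$ overlap. The curves $\gamma_0,\dots,\gamma_{j(i+1)}$ all cut $U_i$. The last of them is disjoint from $\partial U_{i+1}$, which also cuts $U_i$. By (S1) and (S2), $d_{U_i}(\mu,\partial U_{i+1})=O(1)$. This contradicts \eqref{eq:order}.

So if $j(i+1)<j(i)$, then $V_i$ and $V_{i+1}$ are disjoint, by (R2). Swapping these terms gives a reduced expansion and merely interchanges $U_i$ and $U_{i+1}$. After finitely many swaps, $j(i)$ is non-decreasing.

Let $j_1<\dots<j_r$ be its values, so that $r\leq D+1$. Let $q_t$ be the product of the block of terms with $j(i)=j_t$. Then $g=zq_1\cdots q_rf$.

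\smallskip\noindent\emph{Each block misses a curve.}
Suppose $q_t=h_{a+1}\cdots h_b$. The curve $p_a^{-1}\gamma_{j_t}$ does not cut $V_{a+1}$, so it is fixed by $h_{a+1}$. It therefore equals $p_{a+1}^{-1}\gamma_{j_t}$, which does not cut $V_{a+2}$. Continuing, we see that it cuts none of $V_{a+1},\dots,V_b$.

These domains are fixed, so we can choose a fixed curve $\alpha_t$ which cuts none of them. Both $p_a\alpha_t=p_b\alpha_t$ and $\gamma_{j_t}$ are disjoint from $\partial U_{a+1}$, so they are at distance at most $2$. Putting $\alpha_0=o$ and $\alpha_{r+1}=fo$, we obtain
\begin{equation}\label{eq:sum}
\sum_{t=0}^r d_W(\alpha_t,\alpha_{t+1})\leq D+4r.
\end{equation}

\smallskip\noindent\emph{The new word.}
For $1\leq t\leq r$ choose a fixed $e_t\in M(W)$ such that $\beta_t=e_t^{-1}\alpha_t$ is standard. Put $e_0=1$, $e_{r+1}=f$ and $q_t'=e_t^{-1}q_te_t$. Then
\[
g=z\,(e_0^{-1}e_1)\,q_1'\,(e_1^{-1}e_2)\cdots q_r'\,(e_r^{-1}e_{r+1}).
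\]
Each term of $q_t'$ is supported in the annulus about $\beta_t$, or in one of at most two complementary components of $\beta_t$ of positive complexity. Collecting terms and using (L1) and (L2), we write $q_t'$ with at most three letters. Their weight exceeds that of the block by at most $O(1)$.

The element $z$ needs one letter for each component of $\partial W$. Each fixed element $e_t^{-1}e_{t+1}$ is represented by a fixed word, hence one of weight $O(1)$, with at most
\[ K_1\big(d_W(\alpha_t,\alpha_{t+1})+2R_0+1\big) \]
letters. Here $R_0$ is the largest distance from $o$ to a standard curve.

The resulting word has weight at most $\wt(w_n)+O(1)$. By \eqref{eq:sum} and the bound $r\leq D+1$, it has at most $K(D+1)$ letters, where $K$ depends only on $K_1$, $R_0$ and the number of components of $\partial W$.
\end{proof}

This allows us to complete the induction.

\begin{proof}[Proof of Proposition \ref{prop:toll}]
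Given $m_0$, call a word \textbf{taut} if every subword with $m\leq m_0$ letters represents an element $g$ with $m\leq K(D(g)+1)$. Each letter moves $o$ by at most $J$. So the shadow of a taut word is an $m_0$-local quasi-geodesic, with constants independent of $m_0$. By the local-to-global principle in hyperbolic spaces \cite[Chapitre 3]{CDP}, we can fix $m_0$ so that these shadows are uniform quasi-geodesics.

Now take $\lambda_W\geq C_{m_0}+1$. If a word is not taut, apply Proposition \ref{prop:compress} to an offending subword. This removes at least one letter and adds at most $C_{m_0}$ to the weight, so the cost drops by at least one. Hence optimal words are taut, which proves (1).

For (2), concatenate optimal words for $u$ and $u^{-1}g$. After at most $\Delta$ of the above replacements the word is taut. At each replacement, every point of the old shadow is within $Jm_0$ of the new one. So $uo$ is within $\Delta Jm_0$ of a uniform quasi-geodesic from $o$ to $go$, and (2) follows from the stability of quasi-geodesics.
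\end{proof}

\subsection{Contraction}
Let $G=\Mod(\Sigma)$. Fix tolls as in Proposition \ref{prop:toll}, and write $|g|=|g|_\Sigma$ and $d(x,y)=|x^{-1}y|$. Every proper domain of $\Sigma$ is inner. The next lemma gives a condition under which the identity lies almost on a geodesic from $x$ to $y$.

\begin{lemma}\label{lem:gate}
For all $R$ and $E$ there is $C$ with the following property. Let $x,y\in G$ satisfy $D(x),D(y)\leq R$. Call a proper domain $U$ \textbf{left} if $d_U(x\mu,\mu)>E$, and \textbf{right} if $d_U(\mu,y\mu)>E$. Suppose that every boundary curve of a left domain is at distance at least $3$ in $\C(\Sigma)$ from every boundary curve of a right domain. Then
\[ |x|+|y|\leq|x^{-1}y|+C. \]
\end{lemma}

\begin{proof}
Suppose not, and take a sequence of such pairs with $|x|+|y|-|x^{-1}y|\to\infty$. By Proposition \ref{prop:toll}(1), optimal words for $x^{-1}y$ have boundedly many letters. Lemma \ref{lem:reduce} gives a reduced expansion
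\[
x^{-1}y=h_1\cdots h_kf,\qquad \sum_i|h_i|_{V_i}\leq|x^{-1}y|+O(1).
\]
Put $U_i'=xU_i$. By Lemma \ref{lem:pingpong}, each $U_i'$ is eventually left or right. It cannot be both, and we may assume that its type is fixed.

Suppose that $U_i'$ is right and $U_{i+1}'$ is left. By hypothesis these domains overlap, and $d_{U_i'}(x\mu,\mu)\leq E$ and $d_{U_{i+1}'}(\mu,y\mu)\leq E$. By \eqref{eq:order}, both $d_{U_i'}(\mu,\partial U_{i+1}')$ and $d_{U_{i+1}'}(\mu,\partial U_i')$ tend to infinity. This contradicts (S3). So there is $a$ such that $U_i'$ is left for $i\leq a$ and right for $i>a$. Put $u=xp_a$.

We claim that $d_U(\mu,u\mu)=O(1)$, uniformly in $U$. For $U=\Sigma$ this follows from Lemma \ref{lem:support}, since $D(x)\leq R$.

A proper domain $U$ cannot be isotoped both into a left domain and into a right domain, since $\partial U$ would then be disjoint from both boundaries. Suppose that it cannot be isotoped into any left domain. Then $d_U(\mu,x\mu)\leq E$. Moreover, Lemma \ref{lem:support} uniformly bounds $d_U(xp_{i-1}\mu,xp_i\mu)$ for $i\leq a$. Adding these estimates proves the claim for $U$. In the other case we argue in the same way from $y$, using the terms with $i>a$ and applying (S1) to $f$.

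By (S4), $u$ takes only finitely many values. Hence (L2) gives
\[
|x|\leq\sum_{i\leq a}|h_i|_{V_i}+O(1),\qquad|y|\leq\sum_{i>a}|h_i|_{V_i}+O(1).
\]
So $|x|+|y|\leq|x^{-1}y|+O(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Let $X=X_\Sigma$ be the graph of Lemma \ref{lem:realize}, and let $H\leq G$ be convex cocompact. It is enough to verify the criterion of Lemma \ref{lem:criterion} for $H$ in $(G,d)$.

Let $E_0$ bound $d_U(h\mu,h'\mu)$ for $h,h'\in H$ and proper domains $U$. By (S4), a bound on $d_\Sigma(ho,h'o)$ gives a bound on $d(h,h')$. For $x\in G$ choose $\pi x\in H$ such that $(\pi x)o$ is a point of $Ho$ closest to $xo$. Since $Ho$ is quasi-convex, $\pi$ is coarsely Lipschitz and moves points of $H$ a bounded distance.

Let $N$ be large, put $p=\pi x$, and suppose that $d_\Sigma(po,(\pi y)o)\geq N$. This holds once $d(\pi x,\pi y)$ is large enough. A geodesic from $xo$ to $yo$ then fellow-travels a geodesic from $po$ to $(\pi y)o$, which stays close to $Ho$.

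Read an optimal word for $x^{-1}y$ starting at $x$. By Proposition \ref{prop:toll}(1), it passes through elements $x',y'\in G$ such that, for some $q\in H$,
\[
d_\Sigma(x'o,po)\leq\rho,\qquad d_\Sigma(y'o,qo)\leq\rho,\qquad|d_\Sigma(po,qo)-N|\leq\rho.
\]
Here $\rho$ does not depend on $x$, $y$ or $N$. We fix $N\geq3\rho+5$.

Put $E=E_0+M+2\sup_Ud_U(\mu,\mu)$, and let $U$ be a proper domain. If $d_U(x'\mu,p\mu)>E$, then by (S2) some vertex of a geodesic from $x'o$ to $po$ does not cut $U$. So $\partial U$ lies within $\rho+1$ of $po$. If $d_U(p\mu,y'\mu)>E$, then $d_U(q\mu,y'\mu)>E-E_0$, and in the same way $\partial U$ lies within $\rho+1$ of $qo$.

Thus Lemma \ref{lem:gate} applies to $p^{-1}x'$ and $p^{-1}y'$, with $R=N+2\rho$. It gives
\[ d(x',p)+d(p,y')\leq d(x',y')+C. \]
Since $x'$ and $y'$ lie on an optimal word from $x$ to $y$, it follows that $d(x,p)+d(p,y)\leq d(x,y)+C$. This proves \eqref{eq:criterion}.
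\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $G$ is acylindrically hyperbolic \cite{Bowditch}. An infinite order reducible element has a power lying in a copy of $\Z^2$, so every generalized loxodromic element is pseudo-Anosov. By Theorem \ref{thm:graph}, the action on $X_\Sigma$ satisfies the hypotheses of Theorem \ref{thm:transfer}. Let $S$ be the resulting generating set.

Part (1) follows from Theorems \ref{thm:graph} and \ref{thm:transfer}(2). Part (2) follows from Theorem \ref{thm:transfer}(1), Lemma \ref{lem:realize} and Proposition \ref{prop:toll}(2).
\end{proof}

\section{Generating sets without strongly contracting elements}\label{sec:negative}

We now add one shortcut of the opposite kind. It undoes a large twist most efficiently by passing half of it on to a neighbouring curve. Differences of commuting twists were used as generators by Rafi and Verberne \cite{RV}, who bounded word length from below with a homomorphism. We use a quasimorphism instead.

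\begin{proof}[Proof of Theorem \ref{thm:none}]
Let $G=\Mod(\Sigma)$, and let $\alpha,\beta$ be distinct disjoint curves whose union does not separate $\Sigma$. On a closed surface of genus at least two, a non-separating twist has positive stable commutator length \cite{EK,Korkmaz}. By Bavard duality \cite{Bavard}, and after pulling back under the map which forgets the punctures, there is a homogeneous quasimorphism $\psi$ on $G$ with $\psi(T_\alpha)=1$. Since $T_\beta$ is conjugate to $T_\alpha$, also $\psi(T_\beta)=1$.

Let $\delta$ be the defect of $\psi$, and let $S_0$ be a finite generating set of $G$. Choose a positive integer $N\geq2\delta+\max_{S_0}|\psi|$, and put
\[
s=T_\alpha^{2N}T_\beta^{-N},\qquad S'=S_0\cup\{s^{\pm1}\}.
\]
Write $d$ for the word metric of $S'$.

The two twists commute, so $\psi(s^j)=jN$. A word containing $e$ letters from $S_0$ is a product of those letters and at most $e+1$ powers of $s$. If it contains $e'$ letters $s^{\pm1}$, its value $g$ therefore satisfies
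\[ |\psi(g)|\leq Ne'+e\max_{S_0}|\psi|+2e\delta\leq N(e+e'). \]
In particular,
\begin{equation}\label{eq:lower}
d(1,T_\alpha^k)\geq k/N\qquad(k\geq0).
\end{equation}

Assume that $\varphi$ is strongly contracting in $\Cay(G,S')$, and put $Y=E(\varphi)$. We first show that $\pi_Y(\gen{T_\alpha})$ is bounded. As $Y$ is virtually cyclic, some $h\in\{T_\alpha,T_\beta\}$ lies outside it. The point $hT_\alpha^k=T_\alpha^kh$ is a bounded distance from $T_\alpha^k$. If $\pi_Y(T_\alpha^k)$ were far enough from $1$, then by (C1) and (C3) both
\[
d_Y(hT_\alpha^k,hY)\quad\text{and}\quad d_{hY}(hT_\alpha^k,Y)=d_Y(T_\alpha^k,h^{-1}Y)
\]
would exceed $B$. This contradicts (C4).

So we can fix $m$ such that $d_Y(T_\alpha^k,\varphi^mT_\alpha^{k'})\geq B$ for all $k,k'$. By (C2), a geodesic between these two points passes uniformly close to $1$. With \eqref{eq:lower} this gives
\begin{equation}\label{eq:far}
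d(T_\alpha^k,\varphi^mT_\alpha^{k'})\geq k/N-O(1)\qquad(k,k'\geq0).
\end{equation}

In genus at least two, any two non-separating curves are joined by a sequence of non-separating curves in which consecutive ones are disjoint \cite[Theorem 4.4]{FM}. If the union of two consecutive curves separates, then one side has positive genus, and we insert a curve which is non-separating in that side. By the change of coordinates principle, we obtain curves $\alpha=\alpha_0,\dots,\alpha_r=\varphi^m\alpha$ and elements $g_i\in G$ with $(\alpha_i,\alpha_{i+1})=(g_i\alpha,g_i\beta)$.

For $n\geq1$ put $k_i=2^{r-i}Nn$. For $i<r$ we have
\[
T_{\alpha_i}^{k_i}\cdot g_i\,s^{-k_{i+1}/N}g_i^{-1}=T_{\alpha_{i+1}}^{k_{i+1}}.
\]
Since $k_{i+1}=k_i-k_{i+1}$ and $T_{\alpha_r}^{k_r}\varphi^m=\varphi^mT_\alpha^{k_r}$, summing over $i$ yields
\[
d(T_\alpha^{k_0},\varphi^mT_\alpha^{k_r})\leq\frac{k_0-k_r}{N}+O(1)=\frac{k_0}{N}-n+O(1),
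\]
where the error does not depend on $n$. For large $n$ this contradicts \eqref{eq:far}.
\end{proof}

\end{document}
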